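\documentclass[a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rank}

\theoremstyle{definition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qst}[thm]{Question}

\title{Banach space actions and finite cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give explicit $21$-regular graphs whose Poincar\'e constant in every Banach space of cotype $q$ is at most $(\log N)^{1-\frac{2}{3q}+o(1)}$, where $N$ is the number of vertices. Consequently, a Banach space has finite cotype if and only if some sequence of bounded degree graphs has Poincar\'e constants $o(\log N)$ in it. Mendel and Naor conjectured this with $O(1)$ in place of $o(\log N)$, which has recently turned out to be false. The saving in our exponent is optimal up to a factor $3$. The result comes from a bound on the orbits of affine isometric actions of an affine group over a free algebra.

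We also prove that every Banach space of cotype $q$ satisfies the metric cotype $q$ inequality at scale $n^{\frac12+\delta}$, for every $\delta>0$. The previous bound was $n^{1+\frac1q}$, and the exponent $\frac12$ is optimal for every $q$. As an application, we determine the worst compression exponent of a finitely generated group in spaces of cotype $q$: it is $1-\frac2q$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Rigidity for group actions on a Banach space $X$ is usually proved by means of $X$-valued Poincar\'e inequalities. Let $\cG$ be a finite connected regular graph with vertex set $V$, where loops and multiple edges are allowed. Its Poincar\'e constant $\pi_{\cG}(X)$ is the least $\pi$ such that
\[
 \inf_{\xi\in X}\big(\E\|f(u)-\xi\|^2\big)^{\frac12}\leq\pi\,\big(\E\|f(u)-f(v)\|^2\big)^{\frac12}
\]
for all $f\colon V\to X$. Here $u$ is a uniformly random vertex and $v$ is obtained from $u$ by one step of the random walk. A sequence of graphs of bounded degree and growing size is an expander with respect to $X$ if these constants are bounded.

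De Laat and de la Salle \cite{dLdlS} showed that a large enough two-sided $L^2$-spectral gap in the links of a complex gives Poincar\'e inequalities and fixed points in a given uniformly curved space. Lafforgue \cite{Laf08,Laf09} constructed groups with the fixed point property on all spaces of non-trivial type, and expanders with respect to all these spaces. A basic question is for which Banach spaces any rigidity of this kind remains.

There is an obvious limit. In a classical expander the lazy random walk mixes in $O(\log|V|)$ steps, so the triangle inequality gives $\pi_\cG(X)=O(\log|V|)$ for every $X$. If $X$ contains the spaces $\ell^\infty_n$ uniformly, then no graphs of bounded degree do better. By the Maurey--Pisier theorem \cite{MP}, the remaining spaces are exactly those of finite cotype. Mendel and Naor \cite[Section 1.1]{MN14} conjectured that each of them admits an expander.

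This conjecture is false, because there is a space of finite cotype into which every separable metric space embeds coarsely \cite{Univ}. This leaves open whether finite cotype forces any improvement at all on the trivial bound $\log|V|$. We show that it does, by a power, and on one explicit sequence of graphs.

\subsection{Statement of the main results}
All Banach spaces are real. We write $C_q(X)$ for the cotype $q$ constant of $X$, where $2\leq q<\infty$ (see Section \ref{subsec:cotype}).

Let $R=\F_2\langle x,y\rangle$ be the free associative algebra on two generators, and let $\Gamma=R^3\rtimes\mathrm{EL}_3(R)$, acting on columns $(v_1,v_2,v_3)\in R^3$. This group is generated by the set $S$ of the $21$ involutions
\[
 v_a\mapsto v_a+1,\qquad v_a\mapsto v_a+rv_b\qquad(a\neq b,\ r\in\{1,x,y\}),
\]
each of which changes one coordinate. Let $I$ be the ideal generated by $x$ and $y$. For $j\geq1$, let $\cG_j$ be the Schreier graph of $(\Gamma,S)$ on the finite set $V_j=(R/I^j)^3$.

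\begin{thmA}\label{thm:graphs}
Let $X$ be a Banach space of cotype $q$, and let $\delta>0$. There is a constant $K$, depending only on $q$, $C_q(X)$ and $\delta$, such that for all $j$,
\[
 \pi_{\cG_j}(X)\leq K(\log|V_j|)^{1-\frac{2}{3q}+\delta}.
\]
\end{thmA}

For $q>2$, no sequence of bounded degree graphs satisfies such a bound with an exponent below $1-\frac2q$ (Corollary \ref{cor:lower}). So the best possible saving in the exponent has order $\frac1q$. We do not determine its exact value.

Theorem \ref{thm:graphs} shows that Poincar\'e constants do characterize finite cotype.

\begin{corA}\label{cor:char}
For a Banach space $X$, the following are equivalent.
\begin{enumerate}[(i)]
\item $X$ has finite cotype.
\item $\pi_{\cG_j}(X)=O((\log|V_j|)^{1-c})$ for some $c>0$.
\item Some sequence of connected regular graphs of bounded degree, with $|V|\to\infty$, has $X$-valued Poincar\'e constants $o(\log|V|)$.
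\item For every $D>0$, there is a finite metric space $(M,d)$ with at least two points such that every $1$-Lipschitz map $f\colon M\to X$ satisfies
\[
 \sum_{u,v\in M}\|f(u)-f(v)\|\leq\frac1D\sum_{u,v\in M}d(u,v).
\]
\end{enumerate}
\end{corA}

In particular, if all finite metric spaces embed into $X$ with bounded \emph{average} distortion, then $X$ contains the spaces $\ell^\infty_n$ uniformly.

We deduce Theorem \ref{thm:graphs} from a statement about actions of $\Gamma$.

\begin{thmA}\label{thm:actions}
Let $X$ be a Banach space of cotype $q$, and let $\delta>0$. There is a constant $K$, depending only on $q$, $C_q(X)$ and $\delta$, with the following property. For every affine isometric action of $\Gamma$ on $X$, every $\xi\in X$ and every $v\in R^3$ whose entries have degree less than $j$,
\[
 \|v\cdot\xi-\xi\|\leq K\,(2^j)^{1-\frac{2}{3q}+\delta}\,\max_{s\in S}\|s\cdot\xi-\xi\|.
\]
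\end{thmA}

By counting, most of these $v$ have word length at least a constant times $2^j$. The main step in the proof is a Poincar\'e inequality for the rank metric on matrices over a finite field (Theorem \ref{thm:rank}). It rests on the observation that a single perturbation of rank one can raise or lower the multiplicities of many eigenvalues independently of each other.

Our second result concerns another family of Poincar\'e inequalities, introduced by Mendel and Naor \cite{MN08}. We use the formulation of \cite{EMN}. The metric cotype $q$ inequality in dimension $n$, at scale $m$ and with constant $K$, states that every $f\colon\Z_{2m}^n\to X$ satisfies
\begin{equation}\label{eq:metriccotype}
 \sum_{j=1}^n\E\|f(z+me_j)-f(z)\|^q\leq K^qm^q\,\E\|f(z+\eps)-f(z)\|^q,
\end{equation}
where $z\in\Z_{2m}^n$ and $\eps\in\{-1,1\}^n$ are uniform and independent. A Banach space has cotype $q$ if and only if \eqref{eq:metriccotype} holds with a fixed $K$ at some scale $m=m(n)$. The applications depend on how small $m$ can be taken, a problem raised in \cite{MN08}. For general spaces of cotype $q$, the best bound we know of is $m=O(n^{1+\frac1q})$, due to Giladi, Mendel and Naor \cite{GMN}. It turns out that the optimal exponent does not depend on $q$.

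\begin{thmA}\label{thm:scale}
Let $X$ be a Banach space of cotype $q$, and let $r\geq1$ be an integer. Then \eqref{eq:metriccotype} holds with $K=32(6C_q(X))^r$ for all $n$ and all even $m\geq n^{\frac12+\frac1r}$. Conversely, for every $q\in[2,\infty)$ there is a space of cotype $q$ in which \eqref{eq:metriccotype} forces $m\geq K^{-\frac q2}\sqrt n$.
\end{thmA}

This gives the exact answer to the question of how well an arbitrary finitely generated group can act on a space of cotype $q$.

\begin{thmA}\label{thm:compression}
There is a solvable group $H$ with four generators and word metric $d$ that has the following property. If $X$ has cotype $q$ and $F\colon H\to X$ is a Lipschitz map such that
\[
 \|F(g)-F(h)\|\geq c\,d(g,h)^\alpha\qquad(g,h\in H)
\]
for some $c,\alpha>0$, then $\alpha\leq1-\frac2q$.

On the other hand, for $q>2$, every finitely generated group has an affine isometric action on a space of cotype $q$ with $\|g\cdot0\|=|g|^{1-\frac2q}$ for all $g$.
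\end{thmA}

\subsection{Relation to other work}
Bounded Poincar\'e constants are known under hypotheses stronger than finite cotype. Examples are non-trivial type \cite{Laf09}, superreflexivity \cite{Laf08,MN14}, and finite cotype together with an unconditional basis or a lattice structure \cite{Oza,Pis}. For general spaces of finite cotype, we know of no earlier bound $o(\log|V|)$. Inequality \eqref{eq:metriccotype} does not give one, because the pairs on its left-hand side are far from typical.

The graphs $\cG_j$ are of the kind introduced by Margulis, and they are classical expanders by Kassabov's relative property (T) theorem \cite{Kas}. We do not use this. Lemma \ref{lem:classes} is an elementary case of Thompson's theorem on invariant factors under rank one perturbations \cite{Tho}.

The scale $m=O(n^{\frac1q})$ is known for spaces of non-trivial type and cotype $q$ \cite{MN08}, for $q$-barycentric spaces \cite{EMN}, and, with $q=2$, for $L^1$ \cite{CWX} and the trace class \cite{JLW}; see also \cite{Wang}. The proof of Theorem \ref{thm:scale} starts from the smoothing and approximation method of \cite{MN08,GMN}. It was shown in \cite{GMN} that this method, used with one smoothing kernel, cannot go below $n^{\frac12+\frac1q}$. We pass this barrier by letting the kernel depend on the direction and by applying the cotype inequality along a tree.

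Groups with poor compression in uniformly convex spaces, in $L^p$-spaces and in spaces of non-trivial type were studied in \cite{ADS,Aus,BZ}.

All the matching lower bounds for $q>2$ come from Proposition \ref{prp:holder}. This is a quantitative form of the universality phenomenon of \cite{Univ}, proved with classical Riesz products. We include it to show that our upper bounds have the right shape, and we do not present it as a new result.

\subsection{Organization of the article}
Section \ref{sec:prelim} fixes the notation and describes the spaces used for the lower bounds. Section \ref{sec:rank} treats the rank metric. Theorem \ref{thm:actions}, Theorem \ref{thm:graphs} and Corollary \ref{cor:char} are derived in Section \ref{sec:graphs}. Sections \ref{sec:scale} and \ref{sec:compression} contain the proofs of Theorems \ref{thm:scale} and \ref{thm:compression}, and they can be read directly after Section \ref{sec:prelim}.

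\section{Preliminaries on Banach spaces}\label{sec:prelim}

\subsection{Cotype}\label{subsec:cotype}
The letter $\eps$ always denotes a vector of independent uniform signs. A seminorm $N$ on a real vector space has cotype $q$ with constant $C\geq1$ if
\begin{equation}\label{eq:cotype}
 \sum_{j=1}^kN(\mu_j)^q\leq C^q\,\E\,N\Big(\sum_{j=1}^k\eps_j\mu_j\Big)^q
\end{equation}
for all $k$ and all vectors $\mu_1,\dots,\mu_k$. For the norm of a Banach space $X$, the least such $C$ is $C_q(X)$.

Inequality \eqref{eq:cotype} can be integrated, so every space $L^q(\Omega;X)$ has cotype $q$ with constant $C_q(X)$. By the inequalities of Minkowski and Kahane, $L^2(\Omega;X)$ has cotype $q$ as well, with a constant depending only on $q$ and $C_q(X)$. If $X$ has no finite cotype, then it contains a $2$-isomorphic copy of $\ell^\infty_n$ for every $n$ \cite{MP}. In that case, every finite metric space embeds into $X$ with distortion at most $2$.

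\subsection{Affine isometric actions}
Let a group act on $X$ by affine isometries, and let $\xi\in X$. We write $b(g)=g\cdot\xi-\xi$ and call $b$ the cocycle of the action at $\xi$. We have $\|b(g)-b(h)\|=\|b(g^{-1}h)\|$. Hence $g\mapsto\|b(g)\|$ is subadditive and invariant under inversion.

\subsection{Preduals of H\"older spaces}
Let $(M,d)$ be a metric space, and let $0<\theta<1$. For a finitely supported real measure $\mu$ on $M$ with total mass zero, put
\[
 \|\mu\|=\sup\big\{\langle f,\mu\rangle \;:\; |f(u)-f(v)|\leq d(u,v)^\theta\text{ for all }u,v\in M\big\}.
\]
The completion $\cF_\theta(M)$ is the Lipschitz-free space of $(M,d^\theta)$; see \cite{Kal}. It satisfies $\|\delta_u-\delta_v\|=d(u,v)^\theta$.

\begin{prp}\label{prp:holder}
Let $2<q<\infty$ and $\theta=1-\frac2q$. Then $\cF_\theta(M)$ has cotype $q$.
\end{prp}

\begin{proof}
Let $\mu_1,\dots,\mu_k$ be non-zero, finitely supported and of mass zero, with $\sum_j\|\mu_j\|^q=1$. Real H\"older functions extend from subsets with the same constant, so we may assume that $M$ is finite. Choose $f_j$ of H\"older constant at most $1$ with $\langle f_j,\mu_j\rangle=\|\mu_j\|$, and put $a_j=\|\mu_j\|^{q/2}$. Then
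\[
 \sum_ja_j^2=1\qquad\text{and}\qquad\sum_ja_j^{1+\theta}\langle f_j,\mu_j\rangle=1.
\]
For $t>0$, let $f_j^t(u)=\min_v\big(f_j(v)+t^{\theta-1}d(u,v)\big)$. This function is $t^{\theta-1}$-Lipschitz. Since $d^\theta\leq t^\theta+t^{\theta-1}d$, it satisfies $0\leq f_j-f_j^t\leq t^\theta$. For $l\in\Z$, set
\[
 h_{j,l}=a_j^{1+\theta}\,2^{-l\theta-1}\Big(f_j^{2^l/a_j}-f_j^{2^{l+1}/a_j}\Big).
\]
Then $|h_{j,l}|\leq a_j$, and $h_{j,l}$ is $2^{-l}a_j^2$-Lipschitz. Modulo constants, $\sum_l2^{l\theta+1}h_{j,l}=a_j^{1+\theta}f_j$.

The random function $H_l=\operatorname{Im}\prod_j(1+\mathrm{i}\eps_jh_{j,l})$ is bounded by $\sqrt e$, is $2^{-l}\sqrt e$-Lipschitz, and satisfies $\E[\eps_jH_l]=h_{j,l}$. Therefore $G=\sum_l2^{l\theta+1}H_l$ converges modulo constants, and
\[
 |G(u)-G(v)|\leq2\sqrt e\sum_{l\in\Z}2^{l\theta}\min\big(2,2^{-l}d(u,v)\big)\leq c_\theta\,d(u,v)^\theta,
\]
where $c_\theta$ depends only on $\theta$. We conclude that
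\[
 1=\E\Big\langle G,\sum_j\eps_j\mu_j\Big\rangle\leq c_\theta\,\E\Big\|\sum_j\eps_j\mu_j\Big\|.\qedhere
\]
\end{proof}

For $q>2$, let $X_q=\cF_{1-2/q}(\ell^\infty)$. This space has cotype $q$, and it contains $(M,d^{1-2/q})$ isometrically for every finite metric space $(M,d)$. In a large graph of degree at most $\Delta$, at least half of all pairs of vertices are at distance at least $c(\Delta)\log|V|$. This gives the following bound.

\begin{cor}\label{cor:lower}
Let $q>2$. Every connected regular graph $\cG$ of degree at most $\Delta$ satisfies $\pi_\cG(X_q)\geq c(\Delta)(\log|V|)^{1-\frac2q}$ for some $c(\Delta)>0$.
\end{cor}

\section{Matrices, eigenvalues and Poincar\'e inequalities}\label{sec:rank}

In this section, $\F$ is a finite field with more than $n$ elements, and $M_n(\F)$ carries the metric $\rk(v-w)$, which has diameter $n$.

\begin{thm}\label{thm:rank}
Let $X$ have cotype $q$, and let $f\colon M_n(\F)\to X$ be $1$-Lipschitz. If $a\in M_n(\F)$ is uniformly random, then
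\[
 \big(\E\|f(a)-\E f(a)\|^q\big)^{\frac1q}\leq100\,C_q(X)\,n^{1-\frac{2}{3q}}.
\]
\end{thm}

The proof has three steps. We first reduce the problem to bounding a function $\varphi$ of the rank. We then find a grid in $\ell^\infty_k$ among the probability measures on $M_n(\F)$. Finally, we apply the cotype inequality to this grid to show that $\varphi$ varies slowly.

\subsection{Reduction to a function of the rank}
Put $C=C_q(X)$. For a real measure $\mu$ on $M_n(\F)$ with mass zero, let
\[
 N(\mu)=\Big(\E\Big\|\sum_v\mu(v)f(gvh+a)\Big\|^q\Big)^{\frac1q},
\]
where $g,h\in\mathrm{GL}_n(\F)$ and $a\in M_n(\F)$ are uniform and independent. This seminorm has cotype $q$ with constant $C$. It is invariant under all maps $v\mapsto gvh+a$, and
\begin{equation}\label{eq:Nlip}
 N(\delta_v-\delta_w)\leq\rk(v-w).
\end{equation}
If $\mathbf m$ is the uniform probability measure on $M_n(\F)$, then the quantity to be bounded in Theorem \ref{thm:rank} is $N(\delta_0-\mathbf m)$.

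By the Hahn--Banach theorem, there is a function $\Phi\colon M_n(\F)\to\R$ with $\langle\Phi,\delta_0-\mathbf m\rangle=N(\delta_0-\mathbf m)$ and $|\langle\Phi,\mu\rangle|\leq N(\mu)$ for all $\mu$ of mass zero. Both properties survive averaging $\Phi$ over the maps $v\mapsto gvh$. So we may assume that $\Phi(v)=\varphi(\rk v)$ for a function $\varphi\colon\{0,\dots,n\}\to\R$. Then
\begin{equation}\label{eq:goal}
 N(\delta_0-\mathbf m)\leq\max_{0\leq\rho\leq n}|\varphi(\rho)-\varphi(0)|.
\end{equation}
By \eqref{eq:Nlip}, the function $\varphi$ is $1$-Lipschitz. Since $N$ is translation invariant, for every $z\in M_n(\F)$ and every $\mu$ of mass zero we have
\begin{equation}\label{eq:test}
 \Big|\sum_v\mu(v)\,\varphi(\rk(v-z))\Big|\leq N(\mu).
\end{equation}

\subsection{A grid of conjugacy classes}
Fix an integer $s\geq1$ with $s^3\leq n$. Put $k=s^2$, and choose distinct non-zero elements $\lambda_1,\dots,\lambda_k\in\F$. For $p\in\{0,\dots,s\}^k$, write $|p|=\sum_jp_j$, so that $|p|\leq s^3$. Define
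\[
 A(p)=\lambda_1I_{p_1}\oplus\dots\oplus\lambda_kI_{p_k}\oplus J_{s^3-|p|}\in M_{s^3}(\F),
\]
where $J_l$ is the nilpotent Jordan block of size $l$. Let $P_p$ be the uniform probability measure on the $\mathrm{GL}_{s^3}(\F)$-conjugacy class of $A(p)$. We regard $P_p$ as a measure on $M_n(\F)$ by adding zero rows and columns.

\begin{lem}\label{lem:classes}
We have $N(P_p-P_{p'})\leq\|p-p'\|_\infty$ for all $p,p'\in\{0,\dots,s\}^k$.
\end{lem}

\begin{proof}
By the triangle inequality, we may assume that $\|p-p'\|_\infty=1$. Let $u_j=\min(p_j,p'_j)$ and $D=\bigoplus_j\lambda_jI_{u_j}$. Then $A(p)$ is conjugate to $D\oplus B$, where $B$ is the direct sum of $J_{s^3-|p|}$ and the $1\times1$ matrices $\lambda_j$ with $p_j>u_j$. The $\lambda_j$ are distinct and non-zero, so the minimal polynomial of $B$ equals its characteristic polynomial. Hence $B$ is conjugate to a companion matrix of size $s^3-|u|$.

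The same applies to $A(p')$, with the same $D$. Two companion matrices of equal size differ in at most one column. So there are conjugates $A$ of $A(p)$ and $A'$ of $A(p')$ with $\rk(A-A')\leq1$. The measure $P_p-P_{p'}$ is the average of $\delta_{gAg^{-1}}-\delta_{gA'g^{-1}}$ over $g\in\mathrm{GL}_{s^3}(\F)$, and we conclude by \eqref{eq:Nlip}.
\end{proof}

Each coordinate of $p$ can be read off from a distance. For $s^3\leq\rho\leq n$, put
\[
 z_{j,\rho}=\lambda_jI_{s^3}\oplus I_{\rho-s^3}\oplus0_{n-\rho}.
\]
Then
\begin{equation}\label{eq:readoff}
 \rk(v-z_{j,\rho})=\rho-p_j\qquad\text{for all $v$ in the support of $P_p$.}
\end{equation}

\subsection{From the grid to the Poincar\'e inequality}

\begin{lem}\label{lem:slow}
If $s^3\leq\rho\leq\min(n,8s^3)$, then $|\varphi(\rho)-\varphi(s^3)|\leq72\,C\,s^{3-\frac2q}$.
\end{lem}

\begin{proof}
For $t\in\R$, let $\chi(t)$ be the number of $i\in\{1,\dots,s\}$ with $i\leq t$. For $u\in\R^k$, put $Q(u)=P_{(\chi(u_1),\dots,\chi(u_k))}$. By Lemma \ref{lem:classes},
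\[
 N(Q(u)-Q(u'))\leq\|u-u'\|_\infty+1.
\]
Let $g$ be a standard Gaussian vector in $\R^k$, and define measures of mass zero by
\[
 \mu_j=\E\big[g_j\,Q(sg)\big]\qquad(1\leq j\leq k).
\]

Fix a sign vector $\eps$. It has Euclidean length $s$, so $g=\frac\zeta s\eps+g^\perp$, where $\zeta=\frac1s\langle g,\eps\rangle$ is a standard Gaussian variable independent of $g^\perp$. Since $\E\zeta=0$, we get
\[
 \sum_j\eps_j\mu_j=s\,\E\big[\zeta\,\big(Q(\zeta\eps+sg^\perp)-Q(sg^\perp)\big)\big].
\]
Hence $N(\sum_j\eps_j\mu_j)\leq s\,\E[|\zeta|(|\zeta|+1)]\leq2s$ for every $\eps$. By \eqref{eq:cotype}, there is an index $j$ with
\begin{equation}\label{eq:muj}
 N(\mu_j)\leq2Cs\,k^{-\frac1q}=2Cs^{1-\frac2q}.
\end{equation}

For $1\leq i\leq s$, let
\[
 w_i=\E\big[g_j\mathbf 1_{\{sg_j\geq i\}}\big]=\tfrac{1}{\sqrt{2\pi}}\,e^{-i^2/(2s^2)}\geq\tfrac15.
\]
Put $W=\sum_iw_i\geq\frac s5$, and consider the weighted average
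\[
 \psi(\tau)=\frac1W\sum_{i=1}^sw_i\,\varphi(\tau-i+1)\qquad(s^3-1\leq\tau\leq n).
\]
Since $\varphi$ is $1$-Lipschitz, we have $|\psi(\tau)-\varphi(\tau)|\leq s$. For an integer $\tau$ with $s^3\leq\tau\leq n$, equation \eqref{eq:readoff} gives
\begin{align*}
 \sum_v\mu_j(v)\,\varphi(\rk(v-z_{j,\tau}))&=\E\big[g_j\,\varphi(\tau-\chi(sg_j))\big]\\
 &=\sum_{i=1}^sw_i\big(\varphi(\tau-i)-\varphi(\tau-i+1)\big)\\
 &=W\big(\psi(\tau-1)-\psi(\tau)\big).
\end{align*}
By \eqref{eq:test} and \eqref{eq:muj}, it follows that $|\psi(\tau)-\psi(\tau-1)|\leq10Cs^{-\frac2q}$. Summing over $s^3<\tau\leq\rho$, we obtain
\[
 |\varphi(\rho)-\varphi(s^3)|\leq2s+7s^3\cdot10Cs^{-\frac2q}\leq72Cs^{3-\frac2q}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Apply Lemma \ref{lem:slow} with $s=1,2,4,\dots$, as long as $s^3\leq n$. The intervals $[s^3,8s^3]$ cover $[1,n]$, and the bounds form a geometric progression of ratio at least $4$. Together with $|\varphi(1)-\varphi(0)|\leq1$, this gives
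\[
 |\varphi(\rho)-\varphi(0)|\leq1+96\,C\,n^{1-\frac{2}{3q}}
\]
for all $\rho$. The theorem follows from \eqref{eq:goal}.
\end{proof}

\begin{cor}\label{cor:rank}
Let $b$ be a cocycle of an affine isometric action of the additive group $M_n(\F)$ on a space $X$ of cotype $q$. Then
\[
 \max_a\|b(a)\|\leq200\,C_q(X)\,n^{1-\frac{2}{3q}}\max_{\rk a=1}\|b(a)\|.
\]
\end{cor}

\begin{proof}
The map $b$ is Lipschitz with constant $\max_{\rk a=1}\|b(a)\|$. The mean of an orbit is a fixed point, so $\|b(a)-\E b\|$ does not depend on $a$. Theorem \ref{thm:rank} bounds this common value, and $\|b(a)\|=\|b(a)-b(0)\|$ is at most twice as large.
\end{proof}

\section{From the rank metric to graphs of bounded degree}\label{sec:graphs}

The graph of the rank metric has unbounded degree. To reach a fixed generating set, we iterate Corollary \ref{cor:rank} along the grading of the free algebra.

\begin{proof}[Proof of Theorem \ref{thm:actions}]
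Put $C=C_q(X)$ and $\beta=1-\frac{2}{3q}$. Let $b$ be the cocycle at $\xi$. By homogeneity, it suffices to bound $\|b(v)\|$ under the assumption that $\|b(s)\|\leq1$ for all $s\in S$.

Let $R_i\subset R$ be the space of homogeneous polynomials of degree $i$. It has dimension $2^i$ over $\F_2$. Write $e_1,e_2,e_3$ for the standard basis of $R^3$, and set
\[
 L_i=\max\big\{\|b(re_a)\|\;:\;r\in R_i,\ 1\leq a\leq3\big\}.
\]
Fix an integer $d\geq2$ with $1600\,Cd\leq2^{d\delta}$. Let $c$ be the largest word length of an elementary matrix $E_{aa'}(r)$ with $r\in R_d$. It depends only on $d$.

Let $i\geq d$, $r\in R_d$ and $r'\in R_{i-d}$. For $a'\neq a$, the translation by $rr'e_a$ is the commutator of $E_{aa'}(r)$ with the translation by $r'e_{a'}$. Hence
\begin{equation}\label{eq:product}
 \|b(rr'e_a)\|\leq2(L_{i-d}+c).
\end{equation}

Let $t$ be the power of $2$ with $d<t\leq2d$. Let $\F$ be the field with $2^t$ elements, and put $n=2^d/t$. Then $n$ is an integer and $|\F|>n$. Choose an $\F_2$-linear identification of $R_d$ with $\F^n$. Every element of $R_i$ can be written uniquely as $\sum_wr_ww$, where $w$ runs over the words of length $i-d$ and $r_w\in R_d$. Taking the $r_w$ as columns, we identify $R_i$ with the space of $n\times2^{i-d}$ matrices over $\F$.

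A matrix of rank at most one has columns $z_wu$, with $u\in\F^n$ and $z_w\in\F$. Write $z_w=\sum_{l=1}^tz_{w,l}\,\omega_l$ in a basis $(\omega_l)$ of $\F$ over $\F_2$. The corresponding element of $R_i$ is
\[
 \sum_{l=1}^t(\omega_lu)\cdot\Big(\sum_wz_{w,l}\,w\Big),
\]
which is a sum of $t$ products as in \eqref{eq:product}. So $\|b(re_a)\|\leq4d(L_{i-d}+c)$ whenever $r\in R_i$ has rank at most one.

Now let $r\in R_i$ be arbitrary, viewed as a matrix. The map $A\mapsto(Ar)e_a$ is a homomorphism from the additive group $M_n(\F)$ to $\Gamma$. It sends the identity matrix to $re_a$, and $\rk(Ar)\leq1$ when $\rk A=1$. By Corollary \ref{cor:rank},
\[
 L_i\leq800\,Cd\,2^{d\beta}(L_{i-d}+c).
\]
By the choice of $d$, this implies $L_i+c\leq2^{d(\beta+\delta)}(L_{i-d}+c)$. The numbers $L_0,\dots,L_{d-1}$ are bounded by word lengths that depend only on $d$. Hence $L_i\leq K'2^{i(\beta+\delta)}$ for all $i$, with $K'$ depending only on $d$. Finally, if the entries of $v$ have degree less than $j$, then $\|b(v)\|\leq3\sum_{i<j}L_i$, which gives the theorem.
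\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Equip $V_j$ with the uniform probability measure. The group $\Gamma$ acts on $Y=L^2(V_j;X)$ by linear isometries, and $C_q(Y)$ is bounded in terms of $q$ and $C_q(X)$. Let $f\in Y$. For a random edge $(u,v)$,
\[
 \max_{s\in S}\|s\cdot f-f\|_Y\leq\sqrt{21}\,\big(\E\|f(u)-f(v)\|^2\big)^{\frac12}.
\]
The constant function $\E f$ is the average of the translates $w\cdot f$, where $w\in R^3$ runs over the vectors with entries of degree less than $j$. So Theorem \ref{thm:actions} gives
\[
 \|f-\E f\|_Y\leq\sqrt{21}\,K\,(2^j)^{1-\frac{2}{3q}+\delta}\big(\E\|f(u)-f(v)\|^2\big)^{\frac12}.
\]
It remains to note that $2^j\leq3(2^j-1)=\log_2|V_j|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:char}]
Theorem \ref{thm:graphs} shows that (i) implies (ii), and (ii) clearly implies (iii).

Assume (iii). If $f$ is $1$-Lipschitz on a graph $\cG$, then the average of $\|f(u)-f(v)\|$ over all pairs is at most $2\pi_\cG(X)$. For graphs of bounded degree, the average distance is at least a constant times $\log|V|$. This gives (iv).

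If (i) fails, then every finite metric space embeds into $X$ with distortion at most $2$, so (iv) fails for $D=3$.
\end{proof}

\begin{qst}
Can the exponent $1-\frac{2}{3q}$ in Theorem \ref{thm:graphs} be lowered to $1-\frac2q$, for these or for other graphs?
\end{qst}

\section{The scale in the metric cotype inequality}\label{sec:scale}

Let $\Lambda_n\subset\Z^n$ be the subgroup generated by $\{-1,1\}^n$. It contains $2\Z^n$. We will deduce Theorem \ref{thm:scale} from the following inequality for actions.

\begin{thm}\label{thm:lattice}
Let $b$ be a cocycle of an affine isometric action of $\Lambda_n$ on a Banach space $X$ of cotype $q$. For every integer $r\geq1$ and every even $m>0$,
\[
 \Big(\sum_{j=1}^n\|b(me_j)\|^q\Big)^{\frac1q}\leq16\,(6C_q(X))^r\,\big(m+n^{\frac12+\frac1r}\big)\big(\E\|b(\eps)\|^q\big)^{\frac1q}.
\]
\end{thm}

Put $C=C_q(X)$ and $D=(\E\|b(\eps)\|^q)^{1/q}$. Until Section \ref{subsec:conclusion}, we assume that $n=k^r$ for an integer $k$.

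\subsection{A seminorm on measures}
For $z\in\R^n$, let $[z]\in2\Z^n$ be the vector with coordinates $2\lfloor z_j/2\rfloor$. Let $u$ be uniform in $[0,2)^n$. For a finite signed Borel measure $\mu$ on $\R^n$ with mass zero and finite first moment, define
\[
 N(\mu)=\Big(\E_u\Big\|\int b([z+u])\,d\mu(z)\Big\|^q\Big)^{\frac1q}.
\]
This is a seminorm of cotype $q$ with constant $C$. The action is affine and isometric and $\mu$ has mass zero, so the norm of the integral is a $2\Z^n$-periodic function of $u\in\R^n$. Hence $N$ is translation invariant. By Minkowski's inequality,
\begin{equation}\label{eq:convolution}
 N(\mu*\rho)\leq N(\mu)
\end{equation}
for every probability measure $\rho$ with finite first moment.

Put $\ell(z)=N(\delta_z-\delta_0)$. The function $\ell$ is subadditive, it equals $\|b(z)\|$ on $2\Z^n$, and $N(\delta_0-\rho)\leq\int\ell\,d\rho$. Products of vectors are taken coordinatewise.

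\begin{lem}\label{lem:base}
For $p\in[-1,1]^n$ and $t\in\R$, we have $\big(\E\,\ell(tp\eps)^q\big)^{1/q}\leq2D(|t|+1)$.
\end{lem}

\begin{proof}
By subadditivity, it suffices to prove the bound $2D$ for $t=1$ and all $p$. Given $\eps$, the coordinates of $[p\eps+u]$ are independent. The $j$-th one equals $2\operatorname{sign}(p_j)\eps_j$ with probability $|p_j|/2$, and it is zero otherwise. So $[p\eps+u]$ has the law of $2\eps\mathbf 1_J$, where $J$ is a random set independent of $\eps$. Now $2\eps\mathbf 1_J=\eps-\eps'$, where $\eps'$ is obtained from $\eps$ by changing the signs on $J$. Both $\eps$ and $\eps'$ are uniform, and $\|b(\eps-\eps')\|\leq\|b(\eps)\|+\|b(\eps')\|$.
\end{proof}

\subsection{Smoothing along a tree}
Let $\zeta$ be a standard Gaussian variable. For $w\in\R^n$ and $s>0$, define the measures
\[
 \gamma_{w,s}=\E[\delta_{s\zeta w}],\qquad\gamma'_{w,s}=\E\big[\tfrac{\zeta}{s}\,\delta_{s\zeta w}\big].
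\]
Differentiating the Gaussian density gives
\begin{equation}\label{eq:ftc}
 (\delta_{tw}-\delta_0)*\gamma_{w,s}=\int_0^t\delta_{\tau w}*\gamma'_{w,s}\,d\tau.
\end{equation}

Index the coordinates of $\R^n$ by the words of length $r$ in the alphabet $\{1,\dots,k\}$. For a word $a$ of length $i\leq r$, let $B_a$ be the set of indices that begin with $a$. Given $p\in[-1,1]^n$ and $\eps\in\{-1,1\}^n$, put
\[
 w_a=\sum_{j\in B_a}p_j\eps_je_j,\qquad s_i=k^{\frac i2},\qquad\gamma_a=\gamma_{w_a,s_i},\qquad\gamma'_a=\gamma'_{w_a,s_i}.
\]
Define probability measures $\nu_a$ recursively. Let $\nu_\emptyset=\delta_0$. For a letter $c$, let $\nu_{ac}$ be the convolution of $\nu_a$ with all the $\gamma_{ac'}$, $c'\neq c$. Note that $\nu_a$ does not depend on the signs $\eps_j$ with $j\in B_a$. Finally, put $\mu_a=\gamma'_a*\nu_a$.

For a quantity depending on $p$, on $\eps$ and on a word $a$ of length $i$, let $\|\cdot\|_{(i)}$ denote its $L^q$-norm with respect to uniform independent $a$ and $\eps$, followed by the supremum over $p\in[-1,1]^n$. We set
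\[
 \sigma_i=\|N(\mu_a)\|_{(i)},\qquad\theta_i=\|N(\delta_0-\gamma_a*\nu_a)\|_{(i)}.
\]
Thus $\sigma_i$ is the size of a smoothed derivative, and $\theta_i$ is the error made by smoothing. We have
\[
 \delta_{tw_a}-\delta_0=(\delta_{tw_a}-\delta_0)*\gamma_a*\nu_a+(\delta_{tw_a}-\delta_0)*(\delta_0-\gamma_a*\nu_a).
\]
By \eqref{eq:ftc} and translation invariance, this gives
\begin{equation}\label{eq:split}
 \|\ell(tw_a)\|_{(i)}\leq\sigma_it+2\theta_i\qquad(t\geq0).
\end{equation}

\begin{lem}\label{lem:sigma}
For $0\leq i\leq r$, we have $\sigma_i\leq4DC^ik^{-\frac iq}$.
\end{lem}

\begin{proof}
We have $\mu_\emptyset=\E[\zeta(\delta_{\zeta p\eps}-\delta_0)]$. So Lemma \ref{lem:base} gives $\sigma_0\leq2D\,\E[|\zeta|(|\zeta|+1)]\leq4D$.

Fix $p$ and a word $a$ of length $i<r$. Let $g$ be a standard Gaussian vector in $\R^k$, and put $Z=s_{i+1}\sum_cg_cw_{ac}$. By definition,
\[
 \mu_{ac}=\E_g\Big[\frac{g_c}{s_{i+1}}\,\delta_Z\Big]*\nu_a.
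\]
Let $\eta\in\{-1,1\}^k$, and let $\eps^\eta$ be obtained from $\eps$ by multiplying the coordinates in $B_{ac}$ by $\eta_c$, for every $c$. Then
\[
 w_a(\eps^\eta)=\sum_c\eta_cw_{ac}(\eps)\qquad\text{and}\qquad\nu_a(\eps^\eta)=\nu_a(\eps).
\]
Write $g=\frac{\zeta}{\sqrt k}\eta+g^\perp$, where $\zeta=\frac{1}{\sqrt k}\langle g,\eta\rangle$ is standard Gaussian and independent of $g^\perp$. Since $s_{i+1}=\sqrt k\,s_i$, we have
\[
 \frac{\langle g,\eta\rangle}{s_{i+1}}=\frac{\zeta}{s_i}\qquad\text{and}\qquad Z=s_i\zeta\,w_a(\eps^\eta)+s_{i+1}\sum_cg^\perp_cw_{ac}(\eps).
\]
Therefore
\[
 \sum_c\eta_c\,\mu_{ac}(\eps)=\mu_a(\eps^\eta)*\rho,
\]
where $\rho$ is the law of $s_{i+1}\sum_cg^\perp_cw_{ac}(\eps)$. By \eqref{eq:cotype} and \eqref{eq:convolution},
\[
 \sum_cN(\mu_{ac}(\eps))^q\leq C^q\,\E_\eta\,N(\mu_a(\eps^\eta))^q.
\]
For each $\eta$, the vector $\eps^\eta$ is uniform. Averaging over $a$ and $\eps$ gives $k\sigma_{i+1}^q\leq C^q\sigma_i^q$, which proves the lemma.
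\end{proof}

\begin{lem}\label{lem:theta}
Let $T=4DC^rk^{1+r(\frac12-\frac1q)}$. For $0\leq i\leq r$, we have $\theta_i\leq4^iT$.
\end{lem}

\begin{proof}
Lemma \ref{lem:base} gives $\theta_0\leq4D\leq T$. Let $a=a_1\dots a_i$ with $i\geq1$, and write $a|h$ for its prefix of length $h$. The measure $\gamma_a*\nu_a$ is the convolution, over $0\leq h<i$, of the laws of
\[
 Z_h=s_{h+1}\sum_{c\in I_h}g_c\,w_{(a|h)c}.
\]
Here $g$ is a standard Gaussian vector in $\R^k$, the set $I_{i-1}$ is the whole alphabet, and for $h<i-1$ the set $I_h$ is the alphabet without $a_{h+1}$. Hence
\[
 N(\delta_0-\gamma_a*\nu_a)\leq\sum_{h<i}\E_g\,\ell(Z_h).
\]

Fix $h$, $g$ and $a_{h+1}$. Define $p'\in[-1,1]^n$ as follows. If the $(h+1)$-st letter of the index $j$ is $c\in I_h$, then $p'_j=p_jg_c/\|g\|_\infty$. Otherwise $p'_j=0$. The vector $p'$ depends neither on $a|h$ nor on $\eps$, and
\[
 Z_h=s_{h+1}\|g\|_\infty\,w_{a|h}(p',\eps).
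\]
By \eqref{eq:split}, the $L^q$-norm of $\ell(Z_h)$ with respect to $a|h$ and $\eps$ is at most $\sigma_hs_{h+1}\|g\|_\infty+2\theta_h$. Since $\E\|g\|_\infty\leq\sqrt k$, Minkowski's inequality and Lemma \ref{lem:sigma} give
\[
 \theta_i\leq\sum_{h<i}\Big(4DC^hk^{1+h(\frac12-\frac1q)}+2\theta_h\Big)\leq\sum_{h<i}(T+2\theta_h).
\]
By induction, the right-hand side is at most $3T\sum_{h<i}4^h\leq4^iT$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:lattice} and Theorem \ref{thm:scale}}\label{subsec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Suppose first that $n=k^r$. Take $i=r$, $t=m$ and $p=(1,\dots,1)$ in \eqref{eq:split}, so that $w_a=\pm e_a$. The two preceding lemmas give
\[
 \Big(\sum_{j=1}^n\|b(me_j)\|^q\Big)^{\frac1q}\leq k^{\frac rq}(\sigma_rm+2\theta_r)\leq4C^rD\big(m+2\cdot4^rk^{1+\frac r2}\big).
\]
For general $n$, let $k=\lceil n^{1/r}\rceil\leq2n^{1/r}$. Let $\Lambda_{k^r}$ act through its projection onto the first $n$ coordinates. This changes neither $D$ nor the left-hand side. Since $2\cdot4^rk^{1+r/2}\leq4\cdot6^rn^{\frac12+\frac1r}$, the theorem follows.
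\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scale}]
Let $\Lambda_n$ act on $L^q(\Z_{2m}^n;X)$ by translations, and apply Theorem \ref{thm:lattice} to the cocycle at $f$. For $m\geq n^{\frac12+\frac1r}$, this gives \eqref{eq:metriccotype} with $K=32(6C_q(X))^r$.

For the converse with $q>2$, equip $\Z_{2m}^n$ with the $\ell^\infty$-metric $d$, and let $f$ be an isometric embedding of $(\Z_{2m}^n,d^{1-2/q})$ into $X_q$. Then \eqref{eq:metriccotype} reads $nm^{q-2}\leq K^qm^q$, that is, $m\geq K^{-q/2}\sqrt n$. For $q=2$, the bound $m\geq K^{-1}\sqrt n$ holds in every metric space with at least two points; see \cite[Lemma 2.3]{MN08} and \cite[Section 1.2]{EMN}.
\end{proof}

\begin{cor}
Let $2<p\leq\infty$ and $0<\theta\leq1$. If $(\ell^p,\|\cdot\|_p^\theta)$ admits a bi-Lipschitz embedding into a space of cotype $q$, then $\frac1q\leq\frac{1-\theta}{2}+\frac\theta p$. In particular, no snowflake of $\ell^p$ embeds into a space of cotype $2$.
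\end{cor}

\begin{proof}
Compose the embedding with the map $z\mapsto\big(m\cos\frac{\pi z_j}{m},\,m\sin\frac{\pi z_j}{m}\big)_{j\leq n}$ from $\Z_{2m}^n$ to $\ell^p$. Then \eqref{eq:metriccotype} gives $n^{1/q}m^\theta=O(mn^{\theta/p})$. Take $m$ of order $n^{\frac12+\frac1r}$, and let first $n$ and then $r$ tend to infinity.
\end{proof}

\begin{qst}
Does every space of cotype $q$ satisfy \eqref{eq:metriccotype} with a fixed constant $K$ at some scale $m=n^{\frac12+o(1)}$?
\end{qst}

\section{Compression of finitely generated groups}\label{sec:compression}

Let $\Omega$ be the set of finitely supported integer sequences $\omega=(\omega_i)_{i\in\Z}$. Let $H$ be the group of affine isometries of $\ell^\infty(\Omega)$ generated by the following four maps:
\begin{enumerate}[(a)]
\item translation by the constant function $1$;
\item multiplication by the function that is $-1$ on $\{\omega_0=0\}$ and $1$ elsewhere;
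\item composition with the map that adds $1$ to $\omega_0$;
\item composition with the shift of $\Omega$.
\end{enumerate}
This group is contained in $\ell^\infty(\Omega)\rtimes\big(\{-1,1\}^\Omega\rtimes(\Z\wr\Z)\big)$, so it is solvable.

Let $A\subset H$ be the subgroup of translations, viewed as an additive group of functions on $\Omega$. Each generator is an isometry that moves the origin by at most $1$. Hence the word length satisfies
\begin{equation}\label{eq:length}
 |v|\geq\|v\|_\infty\qquad(v\in A).
\end{equation}

Fix $n\geq2$. We view a vector $u\in\Z^n$ as a function on $\Z$, equal to $u_j$ at $j=1,\dots,n-1$ and to $u_n$ elsewhere. For $u^1,\dots,u^h\in\Z^n$, let $u^1\otimes\dots\otimes u^h$ be the function $\omega\mapsto\prod_{i=1}^hu^i(\omega_i)$ on $\Omega$.

\begin{lem}\label{lem:short}
For all $\eps^1,\dots,\eps^h\in\{-1,1\}^n$, the function $v=\eps^1\otimes\dots\otimes\eps^h$ belongs to $A$, and $|v|\leq9n^2h$. Consequently, $u^1\otimes\dots\otimes u^h\in A$ for all $u^1,\dots,u^h\in\Lambda_n$.
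\end{lem}

\begin{proof}
Since $|v|=|-v|$, we may assume that $\eps^i_n=1$ for all $i$. Multiplication by $\omega\mapsto\eps^i(\omega_0)$ is then a product of fewer than $n$ conjugates of (b) by powers of (c), and it has length at most $2n^2$. Conjugate the $i$-th of these operators by the power of (d) that moves the coordinate $0$ to the coordinate $i$, and take the product over $i$. The powers of (d) telescope, so multiplication by $v$ has length at most $(2n^2+2)h$. Conjugating (a) by this operator gives the translation by $v$. The last assertion follows by multilinearity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compression}]
We may assume that $F$ is $1$-Lipschitz. We first replace $F$ by a cocycle of $A$, using the averaging argument of Aharoni, Maurey and Mityagin \cite{AMM}. Let $\mathfrak m$ be an invariant mean on the abelian group $A$. For a finitely supported measure $\mu$ on $A$ with mass zero, put
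\[
 N(\mu)^q=\mathfrak m\Big(w\mapsto\Big\|\sum_v\mu(v)F(w+v)\Big\|^q\Big).
\]
The function inside is bounded because $F$ is Lipschitz. The seminorm $N$ is translation invariant and has cotype $q$. The group $A$ acts by affine isometries on the associated Banach space, with cocycle $b(v)=\delta_v-\delta_0$, and
\begin{equation}\label{eq:twosided}
 c|v|^\alpha\leq\|b(v)\|\leq|v|\qquad(v\in A).
\end{equation}

Fix $r$ and $n$, and let $m$ be the least even integer with $m\geq n^{\frac12+\frac1r}$. Put
\[
 \lambda=32\,(6C_q(X))^r\,m\,n^{-\frac1q}.
\]
For $0\leq i\leq h$, define
\[
 B_i=\Big(\E\,\big\|b\big(me_{j_1}\otimes\dots\otimes me_{j_i}\otimes\eps^{i+1}\otimes\dots\otimes\eps^h\big)\big\|^q\Big)^{\frac1q},
\]
where the indices $j_1,\dots,j_i\in\{1,\dots,n\}$ and the sign vectors are uniform and independent. If all tensor factors but the $(i+1)$-st are fixed, then the remaining factor defines a homomorphism $\Lambda_n\to A$. Applying Theorem \ref{thm:lattice} to it and averaging over the other factors, we get $B_{i+1}\leq\lambda B_i$.

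By Lemma \ref{lem:short}, \eqref{eq:length} and \eqref{eq:twosided}, it follows that
\[
 c\,m^{h\alpha}\leq B_h\leq\lambda^hB_0\leq9n^2h\,\lambda^h.
\]
Letting $h\to\infty$ gives $m^\alpha\leq\lambda$. Letting $n\to\infty$ then gives
\[
 \alpha\leq1-\frac{1}{q(\frac12+\frac1r)}.
\]
Since $r$ is arbitrary, $\alpha\leq1-\frac2q$.

For the last assertion, let $G$ be a finitely generated group with its word metric, and let $q>2$. By Proposition \ref{prp:holder}, the space $\cF_{1-2/q}(G)$ has cotype $q$. The formula $g\cdot\mu=g_*\mu+\delta_g-\delta_e$ defines an affine isometric action on it, and $\|g\cdot0\|=|g|^{1-\frac2q}$.
\end{proof}

\end{document}
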